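# Integer polynomials with prescribed Mahler measure: Chinburg's L-values, fractions and transcendental numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd quadratic character $\chi$ and every odd $n\ge1$, we prove that a nonzero integer multiple of $L'(\chi,-n)$ is the logarithmic Mahler measure of a polynomial with integer coefficients. The polynomial has $2n+2$ variables. We also show that the exponential Mahler measure of an integer polynomial can be a non-integral rational number, and that it can be transcendental.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. For a Laurent polynomial $F$ in $k$ variables put $F[t]=F(e(t_1),\dots,e(t_k))$ and
$$m(F)=\int_{\mathbb T^k}\log|F[t]|\,dt,\qquad M(F)=e^{m(F)}.$$

### Previous results

Smyth [Sm] proved that $m(1+x+y)=L'(\chi_{-3},-1)$. In 1984 Chinburg [Ch] asked the following question. Given an odd quadratic character $\chi$ and an odd $n\ge1$, is some nonzero rational multiple of $L'(\chi,-n)$ equal to $m(P)$ for an integer polynomial $P$ in $n+1$ variables? This is the *strong* Chinburg conjecture. The *weak* conjecture allows rational functions.

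For $n=1$ the strong form is known for 18 conductors, by work of Smyth, Ray, Boyd–Rodriguez-Villegas and Liu–Qin. Hokken, Mehrabdollahei and Ringeling [HMR] tabulate these and give eight more numerically. There are isolated examples in higher weight, such as Lalín's for $L(\chi_{-4},4)$ and $\zeta(5)$ [La1, La2].

The best general result is due to Guo and Tao [GT]. They prove the weak conjecture, and for $n=1$ they obtain a polynomial in $\mathbb Q[x,y]$. As they point out, clearing its denominators adds an unwanted logarithm. To my knowledge, integer polynomials were known for only finitely many pairs $(\chi,n)$, even with no restriction on the number of variables.

In one variable, $M(P)$ is an algebraic integer. Boyd [Bo2] observed that in several variables there is reason to believe it is usually transcendental. I know of no earlier proof that it ever fails to be an algebraic integer.

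### New results

For $n\ge1$ let $\Lambda_n$ be the $\mathbb Q$-span of the numbers $\psi_n(s)$, $s\in\mathbb Q$, where
$$\psi_n(s)=\frac1{\pi^n}\sum_{k\ge1}\frac{\sin2\pi ks}{k^{n+1}}\quad(n\text{ odd}),\qquad \psi_n(s)=\frac1{\pi^n}\sum_{k\ge1}\frac{\cos2\pi ks}{k^{n+1}}\quad(n\text{ even}).$$

**Theorem A.** For every positive $\lambda\in\Lambda_n$ there are $P\in\mathbb Z[x_1,\dots,x_{2n+2}]$ and an integer $r\ge1$ with $m(P)=r\lambda$.

If $\chi$ is primitive of conductor $f$ and $\chi(-1)=(-1)^n$, the functional equation gives
$$L'(\chi,-n)=(-1)^{\lfloor n/2\rfloor}\frac{n!\,f^n}{2^{n+1}}\sum_{a=1}^f\chi(a)\psi_n(a/f)\ne0 .$$

**Corollary.** Let $n\ge1$ and let $\chi$ be a real primitive character with $\chi(-1)=(-1)^n$. Then a nonzero integer multiple of $L'(\chi,-n)$ equals $m(P)$ for some $P\in\mathbb Z[x_1,\dots,x_{2n+2}]$.

This covers all of Chinburg's L-values, as well as even characters and all $\zeta'(-2k)$. It settles the existence of integer polynomials with these measures, in a number of variables independent of the conductor. It uses twice as many variables as Chinburg asked for, and **the version with exactly $n+1$ variables remains open**.

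**Theorem B.** There are $P\in\mathbb Z[x_1,\dots,x_4]$ and an integer $r\ge1$ with $M(P)=(8/3)^r$.

**Theorem C.** At least one of the four polynomials
$$(1+x)y+t(1-x),\qquad (1+x)^2(1+y)^2+t^2(1-x)^2(1-y)^2\qquad(t=2,3)$$
has transcendental measure $M$.

By the Boyd–Lawton theorem [Bo1, Lw], the measure of any nonzero integer polynomial is a limit of measures of one-variable integer polynomials. So Theorems B and C each show that *the set of Mahler measures of one-variable integer polynomials is not closed*.

### Method

The case $n=1$ is related to the principle that Li and Wang [LW] apply to slices of a character variety: if a symbol is torsion in $K_2$, its regulator form has a primitive, a volume function. Its use for Mahler measures goes back to Boyd and Rodriguez-Villegas [BRV].

If $A(x)$ is a product of factors $1-\xi x$ with $\xi$ a root of unity, then $\{x,A\}$ is torsion. Hence the integral of $\log|A|$ over an arc is a difference of two volumes, which are sums of dilogarithms. Lemma 2 gives the analogous formula, in every weight, that we need.

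We prescribe the volume difference on one very short arc, or one small cube. We then glue the translates of that cube, using extra variables, so that every Galois conjugate of the resulting polynomial has exactly the prescribed measure. Its norm has integer coefficients. Guo and Tao isolate one embedding with a quotient of two norms; our gluing needs no division.

## 2. Gluing

Fix $n\ge1$. For $q\ge3$ put $h=1/q$, $\xi=e(h)$ and $C=[0,h]^n\subset\mathbb T^n$. For $a$ prime to $q$, let $F^{(a)}$ be the result of applying $\xi\mapsto\xi^a$ to the coefficients of $F$.

**Proposition 1.** Suppose $A\in\mathbb Z[\xi][x_1^{\pm1},\dots,x_n^{\pm1}]$ satisfies the following conditions.

- **(A1)** $A[t]\ge0$ on $\mathbb T^n$, $A[t]>0$ on $C$, and $A$ is invariant under each substitution $x_i\mapsto\xi/x_i$.
- **(A2)** $A$ vanishes on $x_i=\xi^w$ for each $i$ and each $w\not\equiv0,1\pmod q$.
- **(A3)** $\partial A[t]/\partial t_i>0$ on the face $t_i=0$ of $C$, for each $i$.
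- **(A4)** If $t\in C$, $t'\in t+h\mathbb Z^n$ and $t'\notin C$, then $A[t']<A[t]$.
- **(A5)** If $a\not\equiv\pm1\pmod q$, then $\max_{\mathbb T^n}|A^{(a)}[t]|<\min_CA[t]$.

Then for every large $N$ there is an integer polynomial $P$ in $2n+2$ variables with
$$m(P)=\varphi(q)Nq^n\int_C\log A[t]\,dt,$$
where $\varphi$ is Euler's function.

*Proof.* **Step 1: exponents.** Let $R$ be the set of integers $0<a<q/2$ prime to $q$. We construct vectors $v_{a,j},d_{i,w}\in\mathbb Z^{n+2}$, for $a\in R$, $j\in(\mathbb Z/q)^n$, $1\le i\le n$ and $w\in\mathbb Z/q$, such that:

- **(V1)** the $v_{a,j}$ are distinct vertices of their convex hull;
- **(V2)** $v_{a,j}-v_{a,j-a\mathbf e_i}=d_{i,j_i}$;
- **(V3)** $d_{1,w_1},\dots,d_{n,w_n}$ are linearly independent for all $w_1,\dots,w_n$.

Condition (V2) is a homogeneous linear system over $\mathbb Q$. The other two conditions are open and invariant under scaling. It therefore suffices to find a real solution.

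Put $\theta_i=1+\pi(2j_i+a)/q$ and
$$v_{a,j}=\left(\frac{\cos\theta_1}{\sin(\pi a/q)},\dots,\frac{\cos\theta_n}{\sin(\pi a/q)},\ a,\ Ka^2+\frac{\sum_i\cos2\theta_i}{\sin(2\pi a/q)}\right).$$
Then (V2) holds with
$$d_{i,w}=-2\sin(1+2\pi w/q)\,\mathbf e_i-2\sin(2+4\pi w/q)\,\mathbf e_{n+2}.$$
Since $\pi$ is irrational, (V3) holds and the points $v_{a,j}$ are distinct.

For fixed $a$ the points lie on a strictly convex paraboloid, because $\cos2\theta=2\cos^2\theta-1$. So each is the unique minimizer, among points with the same $a$, of a linear form $y_{n+2}-L(y_1,\dots,y_n)$ independent of $K$. After subtracting $2Ka\,y_{n+1}$ from this form, it is the unique minimizer among all the points, provided $K$ is large. This proves (V1).

**Step 2: the polynomial.** With $Y=(Y_1,\dots,Y_{n+2})$, put
$$Q(x,Y)=\sum_{a\in R}\sum_j A^{(a)}(\xi^{-j_1}x_1,\dots,\xi^{-j_n}x_n)^N\,Y^{v_{a,j}}.$$
On $x_i=\xi^w$, only terms with $j_i\in\{w,w-a\}$ survive, by (A2). When $j_i=w$, the terms indexed by $(a,j)$ and $(a,j-a\mathbf e_i)$ have equal coefficients there, by (A1). Hence (V2) gives
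$$Q=0\quad\text{on}\quad\{x_i=\xi^w,\ Y^{d_{i,w}}=-1\}.\tag{1}$$

Let $P$ be $\prod_{b\in(\mathbb Z/q)^\times}Q^{(b)}$, multiplied by a monomial that clears negative exponents. It has integer coefficients. It suffices to prove that, for every $b$,
$$m(Q^{(b)})=Nq^n\int_C\log A[t]\,dt.\tag{2}$$

Complex conjugation preserves $m$, so we may assume $ab\equiv1$ for some $a\in R$. Put $p_k=v_{a,ak}$. Then
$$Q^{(b)}(e(t),Y)=\sum_{k\in(\mathbb Z/q)^n}A[t-hk]^NY^{p_k}+\text{other terms}.$$
The coefficients of the other terms are $N$-th powers of translates of the conjugates in (A5). By (1), $Q^{(b)}$ vanishes when $t_i=hk_i$ and $Y^{p_k-p_{k-\mathbf e_i}}=-1$.

**Step 3: no zeros over the open cubes.** We claim that for large $N$, every $k$ and every $t$ in the interior of $hk+C$, the map $Y\mapsto Q^{(b)}(e(t),Y)$ has no zero on the unit torus and is homotopic to $Y^{p_k}$ as a map to $\mathbb C^\times$.

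We treat $k=0$ and $t\in(0,h/2]^n$. The finitely many other cases are identical, using the nearest wall in each coordinate. Put
$$Z_i=Y^{-d_{i,0}},\qquad r_i=\left(\frac{A[t+h\mathbf e_i]}{A[t]}\right)^N,$$
$$G=\frac{Q^{(b)}(e(t),Y)}{A[t]^NY^{p_0}},\qquad H=\prod_{i=1}^n(1+r_iZ_i).$$
By (A4), $0\le r_i<1$, so $H$ is nonvanishing and null-homotopic. It suffices to show that $|G-H|<|H|$.

Suppose this fails at points $(t^N,Y^N)$ for a sequence $N\to\infty$. Passing to a subsequence, assume that $t^N\to t^*$, that $Nt_i^N$ is bounded for $i$ in a set $J$, and that $Nt_i^N\to\infty$ for $i\notin J$. Freeze $t_i=t_i^N$ for $i\notin J$, and substitute $t_i=s_i/N$ for $i\in J$. Put $b_i=\partial_i\log A[t^*]$. By (A3), $b_i>0$ whenever $t_i^*=0$.

As functions of $(s,Y)$, both $G$ and $H$ converge on compact sets, with all derivatives, to
$$\prod_{i\in J}(1+e^{-2b_is_i}Z_i).\tag{3}$$
Indeed, by (A4) and (A5), every term of $G$ decays exponentially, with its derivatives, except those with $k=-\epsilon$, where $\epsilon\in\{0,1\}^n$ is supported on $\{i:t_i^*=0\}$. For such $\epsilon$, (A1) says that $A[t+h\epsilon]$ is obtained from $A[t]$ by negating the coordinates with $\epsilon_i=1$. The corresponding term is therefore
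$$Z^\epsilon\exp\Big(-2\sum_{\epsilon_i=1}Nt_i\,b_i^\epsilon(t)\Big),$$
where $b_i^\epsilon$ is smooth near $t^*$ and $b_i^\epsilon(t^*)=b_i$. This term tends to zero, with its derivatives, unless $\epsilon$ is supported in $J$. In that case it tends to the corresponding term of (3). The same argument applies to each $r_i$, and hence to $H$.

For each $i\in J$, both $G$ and $H$ vanish on $\{s_i=0,\ Z_i=-1\}$. By (V3), the arguments of the $Z_i$ are part of a linear coordinate system on the universal cover of the $Y$-torus. For each $i\in J$ in turn, apply the fundamental theorem of calculus along the segment joining $(s_i,\arg Z_i)$ to the nearest point of $\{0\}\times(\pi+2\pi\mathbb Z)$. Since all derivatives of $G-H$ tend to zero, at our points we get
$$|G-H|\le o(1)\prod_{i\in J}(s_i+|1+Z_i|).$$

On the other hand, for $0\le r\le1$ and $|Z|=1$,
$$|1+rZ|\ge\max\{1-r,\ |1+Z|/2\}.$$
For $i\in J$ we have $r_i=1$ at $s_i=0$, so the $C^1$ convergence gives $1-r_i\ge\kappa s_i$ with a fixed $\kappa>0$. For $i\notin J$ we have $r_i\to0$. Thus $|H|$ is at least a positive constant times $\prod_{i\in J}(s_i+|1+Z_i|)$. This is a contradiction, and the claim follows.

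**Step 4: Jensen's formula.** This is the standard vertex argument for amoebas (cf. [PR]). Fix $t$ in the interior of $hk+C$. By (V1), there is an integer vector $\nu$ such that $p_k$ uniquely minimizes $\nu\cdot v_{a,j}$. For $Y$ in the unit torus,
$$z\longmapsto z^{-\nu\cdot p_k}\,Q^{(b)}(e(t),z^{\nu_1}Y_1,\dots,z^{\nu_{n+2}}Y_{n+2})$$
is a polynomial with constant term $A[t-hk]^NY^{p_k}$. By Step 3 it has no zero on $|z|=1$ and has winding number zero, so it has no zero in the disc. The mean of its log modulus on $|z|=1$ is therefore $N\log A[t-hk]$. Integrating over $Y$ and $t$ proves (2). ∎

## 3. Representing numbers by splines

Put
$$\ell(t)=\log|1-e(t)|=-\sum_{k\ge1}\frac{\cos2\pi kt}{k},\qquad I(c)=\int_{\mathbb T}c\,\ell .$$
Then
$$I(1)=0,\qquad I(c(k\,\cdot))=I(c)/k\quad(k\ge1).\tag{4}$$

A *spline* will mean a piecewise polynomial function of degree less than $n$ and of class $C^{n-2}$, with rational coefficients and with break points in $\frac1q\mathbb Z$ for some $q$. For $n=1$ this means a step function, and values at jumps are ignored. Let $\mathcal S$ be the $\mathbb Q$-space of even splines on $\mathbb T$, with the sup norm. For $t\in\mathbb T$, $|t|$ denotes the distance to $0$.

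We use standard facts about B-splines [dB, Ch. IX]. Let $h=1/q$, and let $\beta_h$ be the density of a sum of $n$ independent variables uniform on $[-h/2,h/2]$. A spline with break points in $h\mathbb Z$ has a unique expansion
$$c(t)=\sum_{s\in nh/2+h\mathbb Z}c_s\,h\beta_h(t-s),\qquad c_s\in\mathbb Q.\tag{5}$$
The constant $1$ has all $c_s=1$. It follows that $\mathcal S$ approximates every even continuous function uniformly.

On a grid interval $E$, the $n$ translates that do not vanish form a basis of the polynomials of degree less than $n$. Hence, with $K_n$ depending only on $n$,
$$|c_s|\le K_n\sup_E|c|\qquad\text{if }E\subset\operatorname{supp}\beta_h(\cdot-s).\tag{6}$$

Call $c$ *positive* if all $c_s\ge0$ for some $h$. The same then holds for every $h/k$, since $\beta_h$ is a nonnegative combination of translates of $\beta_{h/k}$.

**Lemma 2.** $\Lambda_n\subset I(\mathcal S)$.

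*Proof.* Let $\tau=\sum\tau_s\delta_s$ be a finite rational combination of point masses at rational points of $\mathbb T$, with total mass zero and parity $(-1)^n$. With $B_n$ the Bernoulli polynomial, the function
$$c(t)=-\frac1{n!}\sum_s\tau_sB_n(\{t-s\})$$
lies in $\mathcal S$, because the leading terms cancel. For $k\neq0$ it has $\hat c(k)=\hat\tau(k)/(2\pi ik)^n$. Parseval's identity gives
$$I(c)=\pm2^{-n}\sum_s\tau_s\psi_n(s).$$

For odd $n$ take $\tau=\delta_s-\delta_{-s}$. For even $n$ take $\tau=\delta_s+\delta_{-s}-2\delta_0$, and use $\psi_n(1/2)-\psi_n(0)=-(2-2^{-n})\psi_n(0)$. ∎

**Lemma 3.** There is a constant $K_n'$ such that every $\lambda\in I(\mathcal S)$ equals $I(c)$ for some $c\in\mathcal S$ that vanishes on $|t|<1/8$ and satisfies $\|c\|\le K_n'|\lambda|$.

*Proof.* Assume $\lambda\ne0$. We first obtain the norm bound.

On the $\mathbb Q$-space $I(\mathcal S)$ consider the seminorm $p(\alpha)=\inf\{\|c\|:I(c)=\alpha\}$. The Hahn–Banach theorem, whose proof applies to $\mathbb Q$-spaces, gives a $\mathbb Q$-linear map $\phi:I(\mathcal S)\to\mathbb R$ with $|\phi|\le p$ and $\phi(\lambda)=p(\lambda)$.

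The functional $\Phi=\phi\circ I$ extends to an $\mathbb R$-linear functional of norm at most $1$ on the uniform closure of $\mathcal S$. It satisfies the identities (4). Put $\kappa=\Phi(\cos2\pi t)$ and $\Psi=\Phi+2\kappa I$. Then $\Psi$ kills $1$ and $\cos2\pi t$. By (4) it kills every $\cos2\pi kt$, and hence every even continuous function. For $n\ge2$ this gives $\Psi=0$.

For $n=1$, let $c\in\mathcal S$ have break points in $\frac1q\mathbb Z$. Choose distinct primes $k_1,\dots,k_r\equiv1\pmod q$ and put
$$F(t)=\sum_{i=1}^r\big(c(k_it)-c(t)\big).$$
In each summand the jumps at $\frac1q\mathbb Z$ cancel. The remaining jumps of different summands occur at different points. So $F$ is within $2\|c\|$ of an even continuous function, and $\Psi(F)$ is bounded independently of $r$. But (4) gives $|\Psi(F)|\ge r|\Psi(c)|/2$. Thus $\Psi=0$ in this case too.

It follows that $p(\lambda)=-2\kappa\lambda\le2|\lambda|$. Choose $c\in\mathcal S$ with $I(c)=\lambda$ and $\|c\|\le3|\lambda|$.

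To clear a neighbourhood of zero, define on $\mathbb R$
$$g(t)=\sum_{i\ge1}2^{1-i}c(t/2^i).$$
Near zero, $c$ is a polynomial in $|t|$. So on any bounded interval a tail of this series sums to a rational polynomial in $|t|$ with the same monomials. Hence $g$ is an even spline. It satisfies $|g|\le2\|c\|$ and $g(2t)-g(t)/2=c(t)$.

Expand $g$ as in (5) with $h$ small, keep the terms whose support meets $[-1/4,1/4]$, and periodize. The result $g_1\in\mathcal S$ agrees with $g$ on that interval, and $\|g_1\|\le2K_n\|c\|$ by (6). By (4), the function $c(t)-g_1(2t)+g_1(t)/2$ has the required properties. ∎

## 4. Constructing the polynomial A

For Theorem B we also need the smooth even kernel $\tilde\ell(t)=\log|2-\sqrt3\,e(t)|$. For Theorem A one takes $\tilde c=0$ below.

**Proposition 4.** Let $c,\tilde c\in\mathcal S$ be positive, with $c$ vanishing near $0$. Put $u=c*\ell+\tilde c*\tilde\ell$. Suppose that $u''(0)<0$ and that $u(t)<u(0)$ for all $t\ne0$. Then a positive integer multiple of $u(0)$ equals $m(P)$ for some $P\in\mathbb Z[x_1,\dots,x_{2n+2}]$.

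Note that $u$ is even, continuous on $\mathbb T$, and smooth near $0$.

*Proof.* Let $q$ tend to infinity through factorials, and put $h=1/q$. We use the centred cube $C_0=[-h/2,h/2]^n$.

**Step 1: discretization.** By (5), $c=\mu*\beta_h$ and $\tilde c=\tilde\mu*\beta_h$. Here $\mu,\tilde\mu$ are even nonnegative measures on $\mathbb T$ with rational masses, supported on $nh/2+h\mathbb Z$. They converge weakly to $c\,dt$ and $\tilde c\,dt$. Put
$$u_q=\mu*\ell+\tilde\mu*\tilde\ell,\qquad U(t)=2^{-n}\sum_{\epsilon\in\{\pm1\}^n}u_q(\epsilon\cdot t)\quad(t\in\mathbb T^n).$$
By the definition of $\beta_h$ we have the exact identity
$$q^n\int_{C_0}U=(u_q*\beta_h)(0)=u(0).\tag{7}$$

The support of $\mu$ avoids a fixed neighbourhood of zero, so $u_q\to u$ near zero with all derivatives. Thus $\min_{C_0}U\to u(0)$. Moreover, there are a fixed box $B=[-\rho,\rho]^n$ and a fixed $\kappa>0$ such that, for large $q$,
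$$\partial_i^2U\le-2\kappa\quad\text{on }B.\tag{8}$$

The function $U$ is even in each variable. It is invariant under translation by
$$\Gamma=\{\gamma\in\mathbb T^n:\epsilon\cdot\gamma=0\text{ for all }\epsilon\}\subset\{0,\tfrac12\}^n.$$

If nonnegative measures $\nu_q$ converge weakly to $\nu$ and $t_q\to t$, then truncating $\ell$ from below shows that
$$\limsup\,(\nu_q*\ell)(t_q)\le(\nu*\ell)(t).\tag{9}$$
The same holds for $\tilde\ell$. Since $u$ has its only maximum at $0$, it follows that for large $q$
$$\sup_{t\notin\Gamma+B}U(t)<\min_{C_0}U.\tag{10}$$

**Step 2: Galois conjugates.** Translate $\mu,\tilde\mu$ by $nh/2$ to obtain measures $\mu',\tilde\mu'$ on $h\mathbb Z/\mathbb Z$. For $a$ prime to $q$, let $\nu_a,\tilde\nu_a$ be their images under multiplication by $a$. Let $\eta_a$ be $0$ or $1/2$ according as $\xi\mapsto\xi^a$ fixes or negates $\sqrt3$. Put
$$u^{(a)}(t)=(\nu_a*\ell)(t)+(\tilde\nu_a*\tilde\ell)(t+\eta_a).$$
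We claim that for large $q$
$$\sup_{\mathbb T}u^{(a)}<\min_{C_0}U\qquad\text{for all }a\not\equiv\pm1\pmod q.\tag{11}$$

Suppose this fails along a sequence of pairs $(q,a)$. Let $r(k)$ be a residue of $ak$ modulo $q$ of least absolute value. Passing to a subsequence, assume that for each $k\in\mathbb Z$ either $r(k)$ is eventually constant or $|r(k)|\to\infty$. The integers of the first kind form a subgroup $d\mathbb Z$, with $d\ge0$.

We have $\hat\nu_a(k)=\widehat{\mu'}(r(k))$. Since $\hat c(r)=\hat\mu(r)\big(\sin(\pi rh)/(\pi rh)\big)^n$,
$$|\widehat{\mu'}(r)|\le(\pi/2)^n|\hat c(r)|\qquad(|r|\le q/2).$$
Therefore $\hat\nu_a(k)\to0$ for $k\notin d\mathbb Z$. The same holds for $\tilde\nu_a$.

If $d=0$, both limiting measures are uniform, and (9) gives $\limsup\sup u^{(a)}\le\int_{\mathbb T}u<u(0)$.

If $d\ge1$, then $\gcd(r(d),q)=d$ eventually. As $q$ runs through factorials, this forces $r(d)=\pm d$. Thus $a\equiv\pm1\pmod{q/d}$. Consequently $d\ge2$, and $\eta_a=0$ once $12$ divides $q/d$. The limiting measures are the averages of $c\,dt$ and $\tilde c\,dt$ over translations by $\frac1d\mathbb Z$. So (9) gives
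$$\limsup\,\sup u^{(a)}\le\max_t\frac1d\sum_{k=0}^{d-1}u(t+k/d)<u(0).$$

Both cases contradict $\min_{C_0}U\to u(0)$. This proves (11).

**Step 3: a factor vanishing on the other walls.** For $k\in\{2,3,5,7,11\}$, let $g_k$ be the indicator of $|t|<kh$ on $\mathbb T$, and put
$$z_k(t)=\frac{k\,g_k(kt)-g_k(t)}{k-1}.$$
By (4), $I(z_k)=0$. The function $z_k$ equals $1$ on $|t|<h$ and $-1/(k-1)$ on $h<|t|<kh$. It equals $k/(k-1)$ within distance $h$ of the nonzero points of $\frac1k\mathbb Z/\mathbb Z$, and it vanishes elsewhere. Put
$$\omega=240\Big(1+z_2-\tfrac12(z_3+z_5+z_7+z_{11})\Big).$$
Then $I(\omega)=0$. Also $\omega=0$ on $|t|<h$, and $\omega$ is a positive even integer on every other interval of the grid $h\mathbb Z$. Define the even trigonometric polynomial
$$\Omega(t)=\prod_{s\in(h/2+h\mathbb Z)/\mathbb Z}|1-e(t-s)|^{\omega(s)}.$$
Its zeros are exactly the points of $h/2+h\mathbb Z$ other than $\pm h/2$, and
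$$\int_{-h/2}^{h/2}\log\Omega=I(\omega)=0.\tag{12}$$

For large $q$ we also have
$$\max_{|t|\le h/2}\Omega(t+\tfrac12)<\min_{|t|\le h/2}\Omega(t).\tag{13}$$
To see this, write $t=h\tau$ with $|\tau|\le1/2$. The constant $240$ in $\omega$ contributes $|2\cos\pi\tau|^{240}$ to both $\Omega(t)$ and $\Omega(t+\frac12)$. The rest of $\omega$ contributes a fixed number of factors, with the points $s$ clustered around fixed rationals.

The exponents in the cluster at $0$ sum to zero. So $\Omega(h\tau)$ converges uniformly to a continuous function, which is positive because the zeros at $\tau=\pm1/2$ cancel. The exponents in the cluster at $1/2$ are positive, so $\Omega(\frac12+h\tau)\to0$ uniformly. This proves (13).

**Step 4: verification.** Fix a large $q$. For a large and sufficiently divisible integer $K$, define $A$ by
$$A\big[t+(\tfrac h2,\dots,\tfrac h2)\big]=e^{KU(t)}\prod_{i=1}^n\Omega(t_i).$$
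This is a product of factors $2-z-z^{-1}$ and $7-2\sqrt3(z+z^{-1})$, where each $z$ is a power of $\xi$ times a monomial in the $x_i=e(t_i+h/2)$. Since $\sqrt3\in\mathbb Z[\xi]$, the coefficients of $A$ lie in $\mathbb Z[\xi]$.

Conditions (A1) and (A2) hold by construction. By (8) and evenness, $\partial_iU\ge\kappa h$ on the face $t_i=-h/2$ of $C_0$. So (A3) holds for large $K$.

In $\log|A^{(a)}|$, each sign vector $\epsilon$ contributes $2^{-n}K$ times a value of $u^{(a)}$. The contribution of $\Omega$ is bounded above independently of $K$. Hence (11) gives (A5) for large $K$.

For (A4), let $t\in C_0$ and $t'\in t+h\mathbb Z^n$, with $t'\notin C_0$. If $t'\notin\Gamma+B$, the inequality follows from (10) for large $K$.

Otherwise write $t'=t''+\gamma$ with $t''\in B$ and $\gamma\in\Gamma$. Since $q$ is even, $t''\in t+h\mathbb Z^n$. So for each $i$, either $t_i''=t_i$ or $|t_i''|+|t_i|\ge h$. In both cases $|t_i''|\ge|t_i|$. Put $\delta=\sum_i(|t_i''|-|t_i|)$. By (8) and evenness,
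$$U(t')=U(t'')\le U(t)-\kappa\sum_i\big(|t_i''|^2-|t_i|^2\big)\le U(t)-\kappa h\delta.$$
The functions $\Omega$ and $\Omega(\cdot+\frac12)$ are even and Lipschitz. Therefore
$$\prod_i\frac{\Omega(t_i')}{\Omega(t_i)}\le\vartheta_\gamma+L\delta,$$
with constants independent of $t,t',K$. Here $\vartheta_0=1$, and $\vartheta_\gamma<1$ for $\gamma\ne0$ by (13). If $\gamma=0$, then $\delta>0$ because $t'\notin C_0$. In either case
$$(\vartheta_\gamma+L\delta)\,e^{-K\kappa h\delta}<1$$
once $K\kappa h\ge L$. This proves (A4).

By (7) and (12), the mean of $\log A$ over $C$ is $Ku(0)$. Proposition 1 completes the proof. ∎

## 5. Proof of Theorem A

Let $w=\mathbf 1_{\{|t|\ge1/16\}}*\ell$. This is an absolutely continuous even function. Almost everywhere on $(0,1/2)$,
$$w'(t)=\ell(t-\tfrac1{16})-\ell(t+\tfrac1{16})<0.$$
So $w$ has its only maximum at $0$.

Define $c_0\in\mathcal S$ by (5) on a fine grid, with coefficient $1$ for $|s|\ge1/16$ and $0$ otherwise. Then $c_0$ is positive, vanishes on $|t|\le1/20$, and equals $1$ on $|t|\ge1/10$. As the grid is refined, $c_0$ tends to $\mathbf 1_{\{|t|\ge1/16\}}$ in $L^2$, so $c_0*\ell\to w$ uniformly. Fix $c_0$ such that
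$$\max_{|t|\ge1/20}(c_0*\ell)(t)<(c_0*\ell)(0).\tag{14}$$
Since $w$ has mean zero, $w(0)>0$, and we may also assume $I(c_0)>0$.

Let $\lambda\in\Lambda_n$ be positive. Choose a rational $r>0$ with $r\lambda$ very close to $I(c_0)$. By Lemmas 2 and 3 there is $c_1\in\mathcal S$, vanishing on $|t|<1/8$ and as small as we wish, with $I(c_1)=r\lambda-I(c_0)$. Put $c=c_0+c_1$ and $u=c*\ell$, so that $u(0)=r\lambda$.

On a fine grid, (6) shows that the coefficients of $c_1$ are small, and that they are nonzero only where those of $c_0$ equal $1$. Thus $c$ is positive.

Since $\ell''<0$ away from $0$, we have $u''<0$ on $|t|<1/20$. By evenness, $u(t)<u(0)$ for $0<|t|<1/20$. For $|t|\ge1/20$ the same inequality follows from (14), since $c_1$ is small.

Proposition 4, with $\tilde c=0$, gives an integer polynomial whose measure is a positive rational multiple of $\lambda$. A power of it proves the theorem. ∎

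## 6. Proof of Theorem B

Take $n=1$ and $\tilde c=\mathbf 1_{\{|t|\le1/12\}}$. Let $z=(3+i\sqrt3)/4$, and let
$$D(z)=\operatorname{Im}\operatorname{Li}_2(z)+\arg(1-z)\log|z|$$
be the Bloch–Wigner dilogarithm. The triangle with vertices $0,1,z$ has angles $\pi/6,\pi/3,\pi/2$. Kummer's formula [Za] says that for a triangle $0,1,z$ in the upper half-plane with angles $\theta_j$, one has $D(z)=\frac12\sum_jD(e^{2i\theta_j})$. Hence
$$\lambda_0:=D(z)/\pi=\tfrac12\big(\psi_1(\tfrac16)+\psi_1(\tfrac13)\big)\in\Lambda_1.$$
Integrating the Fourier series of $\tilde\ell$, and using $|z|=\sqrt3/2$ and $\arg(1-z)=-\pi/3$, we get
$$(\tilde c*\tilde\ell)(0)=\tfrac16\log2-\tfrac1\pi\operatorname{Im}\operatorname{Li}_2(z)=\tfrac16\log\tfrac83-\lambda_0.\tag{15}$$
We will cancel $\lambda_0$ by choosing $c$ with $I(c)=\lambda_0$.

Let $\Pi$ be the Poisson kernel of radius $\sqrt3/2$, so that $\tilde\ell=\log2+\Pi*\ell$. The function $g=\tilde c*\Pi$ is smooth and even. It decreases on $[0,1/2]$, because $g'(t)=\Pi(t+\frac1{12})-\Pi(t-\frac1{12})$. Put
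$$f(t)=g(0)-g(t)+\tfrac13\log\tfrac43\cdot(1-\cos2\pi t).$$
Then $f$ is smooth and even, $f(0)=0$, and $f>0$ elsewhere. Moreover
$$(f*\ell+\tilde c*\tilde\ell)(t)=\tfrac16\log2+\tfrac16\log\tfrac43\cdot\cos2\pi t.\tag{16}$$
Comparing (15) and (16) at zero gives $I(f)=\lambda_0$.

Multiply $f$ by a rescaled smooth even cutoff, with values in $[0,1]$, that equals $0$ on $|t|\le\eta$ and $1$ on $|t|\ge2\eta$. Since $f=O(t^2)$, the change in $f$ and its first two derivatives are bounded and supported in $|t|\le2\eta$. So the change in $f*\ell$ tends to zero in $C^2$ as $\eta\to0$.

Restore the value $I=\lambda_0$ by adding a small multiple of a fixed smooth even function supported in $|t|\ge1/8$. For a small rational $\eta$, this gives a smooth even $f_1\ge0$ with the following properties:

- $f_1$ vanishes on $|t|\le\eta$ and is strictly positive on $|t|\ge1/8$;
- $I(f_1)=\lambda_0$;
- $f_1*\ell+\tilde c*\tilde\ell$ has its only maximum at $0$, with negative second derivative there.

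Approximate $f_1$ uniformly by nonnegative step functions $c\in\mathcal S$ vanishing on $|t|<\eta$. By Lemmas 2 and 3, a small correction on $|t|\ge1/8$ makes $I(c)=\lambda_0$ exactly and keeps $c\ge0$.

Then $c*\ell\to f_1*\ell$ uniformly on $\mathbb T$ and in $C^2$ on $|t|\le\eta/2$. So a close enough approximation satisfies the hypotheses of Proposition 4. By (15) it has $u(0)=\frac16\log\frac83$. The sixth power of the resulting polynomial proves the theorem. ∎

## 7. Proof of Theorem C

For $t>0$ put
$$P_t=(1+x)y+t(1-x),\qquad S_t=(1+x)^2(1+y)^2+t^2(1-x)^2(1-y)^2.$$
Measures of this kind were evaluated by Lalín [La1] and Vandervelde [Va]. We need only a combination in which the dilogarithms cancel.

For $x$ uniform on the unit circle, $(1-x)/(1+x)=iT$, where $T$ has density $1/(\pi(1+T^2))$ on $\mathbb R$. For $a\ge0$, the mean of $\log(1+a^2T^2)$ is $2\log(1+a)$. Together with Jensen's formula and $m(1+x)=0$, this gives
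$$m(P_t)=\frac2\pi\int_{1/t}^\infty\frac{\log(ts)}{1+s^2}\,ds,\qquad m(S_t)=\frac4\pi\int_0^\infty\frac{\log(1+ts)}{1+s^2}\,ds.$$
Both tend to $0$ as $t\to0$. Their derivatives are, respectively,
$$\frac{2\arctan t}{\pi t}\qquad\text{and}\qquad\frac{2t-(4/\pi)\log t}{1+t^2}.$$
Hence
$$2m(P_t)-m(S_t)+\log(1+t^2)=\frac4\pi\arctan t\cdot\log t.\tag{17}$$

Put $\alpha=\frac4\pi\arctan2$. Since $\arctan2+\arctan3=3\pi/4$, we have $\frac4\pi\arctan3=3-\alpha$. If $M(P_2)$, $M(S_2)$, $M(P_3)$ and $M(S_3)$ were all algebraic, then (17) would make $2^\alpha$ and $3^\alpha$ algebraic.

The number $e^{i\pi\alpha}=(-7-24i)/25$ is algebraic and is not a root of unity, so $\alpha$ is irrational. The six exponentials theorem [Lg, Ch. II] states that if $x_1,x_2$ are $\mathbb Q$-linearly independent complex numbers, and so are $y_1,y_2,y_3$, then some $e^{x_iy_j}$ is transcendental. Take $(x_1,x_2)=(1,\alpha)$ and $(y_1,y_2,y_3)=(i\pi,\log2,\log3)$. All six numbers would be algebraic, a contradiction. ∎

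## References

- [Bo1] D. W. Boyd, *Speculations concerning the range of Mahler's measure*, Canad. Math. Bull. 24 (1981).
- [Bo2] D. W. Boyd, *Mahler's measure and special values of L-functions*, Experiment. Math. 7 (1998).
- [BRV] D. W. Boyd and F. Rodriguez-Villegas, *Mahler's measure and the dilogarithm (I)*, Canad. J. Math. 54 (2002).
- [Ch] T. Chinburg, *Mahler measures and derivatives of L-functions at non-positive integers*, unpublished manuscript, 1984; quoted from [HMR] and [GT].
- [dB] C. de Boor, *A Practical Guide to Splines*, Springer, 1978.
- [GT] X. Guo and Z. Tao, *The weak Chinburg conjecture on Mahler measures*, arXiv:2609.14479.
- [HMR] D. Hokken, M. Mehrabdollahei and B. Ringeling, *Relating Mahler measures and Dirichlet L-values: new evidence for Chinburg's conjectures*, arXiv:2603.20820.
- [La1] M. Lalín, *Some examples of Mahler measures as multiple polylogarithms*, J. Number Theory 103 (2003).
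- [La2] M. Lalín, *On certain combination of colored multizeta values*, arXiv:math/0603442.
- [Lg] S. Lang, *Introduction to Transcendental Numbers*, Addison-Wesley, 1966.
- [Lw] W. Lawton, *A problem of Boyd concerning geometric means of polynomials*, J. Number Theory 16 (1983).
- [LW] W. Li and Q. Wang, *$SL_2(\mathbb C)$-character variety of a hyperbolic link and regulator*, arXiv preprint, 2009.
- [PR] M. Passare and H. Rullgård, *Amoebas, Monge–Ampère measures, and triangulations of the Newton polytope*, Duke Math. J. 121 (2004).
- [Sm] C. J. Smyth, *On measures of polynomials in several variables*, Bull. Austral. Math. Soc. 23 (1981).
- [Va] S. Vandervelde, *A formula for the Mahler measure of $axy+bx+cy+d$*, J. Number Theory 100 (2003).
- [Za] D. Zagier, *The dilogarithm function*, in Frontiers in Number Theory, Physics, and Geometry II, Springer, 2007.
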